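\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,times}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Lb}{\underline{L}}

\title{Shock breakout at the physical vacuum boundary for the compressible Euler equations: global existence and convergence to Sakurai's solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A plane shock running through a polytropic atmosphere into a physical vacuum boundary is studied for all adiabatic constants $1<\gamma\le2$ and all polytropic indices. For an explicit class of large data it is shown that the solution exists globally, that the velocity and the entropy become infinite when the shock reaches the boundary, and that the gas fills all of space immediately afterwards. Near the breakout point every such solution converges to the self-similar solution of Gandel'man, Frank-Kamenetskii and Sakurai. No closeness to that solution is assumed, and in isentropic or convectively stable atmospheres the shock may be arbitrarily weak. The proof combines an invariant region valid at every Mach number with a contraction argument based on barriers.
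\end{abstract}

\section{Introduction}
We study plane symmetric flows of an ideal gas,
\begin{align}
\partial_t\rho+\partial_x(\rho u)&=0,\label{E:MASS}\\
\partial_t(\rho u)+\partial_x(\rho u^2+p)&=0,\\
\partial_t\big(\tfrac12\rho u^2+\tfrac{p}{\gamma-1}\big)+\partial_x\big(\tfrac12\rho u^3+\tfrac{\gamma pu}{\gamma-1}\big)&=0,\label{E:ENERGY}
\end{align}
with density $\rho$, velocity $u$, entropy $S$ and pressure $p=\rho^\gamma e^S$, where $1<\gamma\le2$. At first the gas occupies a region $x<x_b(t)$ which ends at a physical vacuum boundary:
\begin{equation}\label{E:PV}
p=0,\qquad -\infty<\partial_x(\gamma p/\rho)<0,\qquad \dot x_b=u\qquad\text{at }x=x_b(t).
\end{equation}

The existing theory of \eqref{E:PV} concerns solutions without shocks. General solutions contain shocks, and our goal is to determine what happens when one of them hits the boundary. Gandel'man--Frank-Kamenetskii \cite{GFK} and Sakurai \cite{Sak} proposed an answer. By numerical integration they found a self-similar solution of the second kind in which the shock speed blows up like a negative power of the density ahead of it. This solution is expected to attract general shocks \cite[Chapter XII]{ZR}, and it is the standard description of shock breakout in supernovae \cite{MM}. We are not aware of an earlier proof of its stability, even under small perturbations. Here we prove that it attracts an explicit class of large data.

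We first recall related results. Local well-posedness with physical vacuum is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}; see Ifrim--Tataru \cite{IT} and Liu--Luo \cite{LL} for low regularity and variable entropy. The expanding affine motions of Sideris \cite{Sid} were shown to be globally stable by Had\v zi\'c--Jang \cite{HJ} and Shkoller--Sideris \cite{SS}. Rickard--Had\v zi\'c--Jang \cite{RHJ} allowed bounded variable entropy. Rickard \cite{R}, whose paper was our starting point, treated spherically symmetric flows with positive density and an entropy that is unbounded at the boundary. All these global results are for small smooth perturbations, and \eqref{E:PV} persists. In our solutions the flow itself produces unbounded entropy, and the vacuum boundary ceases to exist.

For the isentropic system such behavior is not seen: bounded data with vacuum give global bounded entropy solutions \cite{LPS}. The closest rigorous work on self-similar shocks of the second kind concerns Guderley's converging shock. It was constructed by Jang--Liu--Schrecker \cite{JLS}, and its radial stability is the subject of Cialdea \cite{Cia}.

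\subsection{Lagrangian Mass Coordinates}
Label each particle by the mass $m>0$ between it and the vacuum, and let $v=1/\rho$. Then $x_t=u$, $x_m=-v$, and away from shocks
\begin{equation}\label{E:LAG}
v_t+u_m=0,\qquad u_t-p_m=0,\qquad S_t=0 .
\end{equation}
The characteristic speeds are $0$ and $\pm C$, where $C=\sqrt{\gamma p/v}$.

\subsection{Polytropic Atmospheres and Self-similar Breakout}
Fix $0<\nu<1$ and $g\ge0$. Ahead of the shock we take the exact solution
\begin{equation}\label{E:ATM}
\rho=m^\nu,\qquad p=gm,\qquad u=gt .
\end{equation}
Its density is proportional to $(x_b-x)^n$ with $n=\nu/(1-\nu)$, so every polytropic index $n>0$ occurs. For $g>0$ it satisfies \eqref{E:PV}, and it is a static atmosphere under gravity $g$ seen from a freely falling frame. The case $g=0$ is the cold atmosphere of \cite{Sak}.

\begin{remark}[Entropy of the atmosphere]
For $g>0$ we have $S=\ln g+(1-\gamma\nu)\ln m$. The atmosphere is isentropic if $\gamma\nu=1$ and convectively stable if $\gamma\nu>1$. If $\gamma\nu<1$, then $S\to-\infty$ at the boundary, as in \cite{R}, which corresponds to the endpoint $\nu=0$.
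\end{remark}

A \emph{Sakurai solution} with exponent $\bar b>0$ is a solution with one shock, equal to \eqref{E:ATM} with $g=0$ ahead of it, and of the form
\begin{equation}\label{E:SAK}
(u,p,v)=\big(m^{-\bar b}U,\ m^{\nu-2\bar b}P,\ m^{-\nu}V\big)\big(t/m^{1-\nu+\bar b}\big)
\end{equation}
behind it, with $U,P,V$ smooth. The shock reaches $m=0$ at $t=0$, and the solution is defined for all later times.

\section{Formulation and Main Result}
\subsection{Notation}
We set
\begin{equation}
\mu=\frac{\gamma-1}{2\gamma},\quad M=\sqrt\mu\le\frac12,\quad k=\frac{1+\mu}2,\quad \ell=\frac{1-\mu}2,\quad \varpi=\frac M{1+2M}\le\frac14,
\end{equation}
\begin{equation}
z^\sharp=\frac{\nu\varpi}{1-M},\qquad s^\sharp=2\ell z^\sharp=\nu\varpi(1+M),\qquad y^\flat=\frac{\nu M}{1+M}.
\end{equation}
Note that $z^\sharp\le\frac12$, $y^\flat\le\frac\nu3$ and $s^\sharp\le2ky^\flat$.

The shock starts at $(t,m)=(0,1)$ and is written $t=t_s(m)$. For $m\ge1$ we put $t_s=0$. A subscript $s$ denotes the value at $(t_s(m)+,m)$. We use
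\begin{equation}
\sigma=-\ln m,\qquad \xi=\ln\frac{p_s(m)}{p},\qquad a=m\partial_m\ln p_s,\qquad b=\frac{\nu-a}2 .
\end{equation}
The use of mass and pressure as independent variables goes back to Martin \cite{Mar}.

\subsection{The Characteristic System}
Let $T=\frac mC\partial_t$, $L=T-m\partial_m$ and $\Lb=T+m\partial_m$. The $L$-characteristics run towards the shock, and the $\Lb$-characteristics leave it. By \eqref{E:LAG}, $Lp=-CLu$ and $\Lb p=C\Lb u$. Define
\begin{equation}\label{E:YZS}
y=-L\ln p=\frac mp(p_m-Cu_m),\quad z=-\Lb\ln p=-\frac mp(p_m+Cu_m),\quad s=-\frac{mS_m}{2\gamma}.
\end{equation}
These are scale invariant forms of the gradient variables of Lax \cite{Lax}; see \cite{CY} for variable entropy.

Since $C=\sqrt\gamma\,p^{1-\mu}e^{-S/(2\gamma)}$, we have $[\Lb,L]=2(1-s-\ell(y-z))T$. Apply this to $\ln p$, and to $u$ using $Lu=py/C$ and $\Lb u=-pz/C$:
\[
\Lb y-Lz=(1-s-\ell(y-z))(y+z),\qquad \Lb y+Lz=(1-\ell(y-z))(y-z)+2\mu yz .
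\]
Therefore
\begin{align}
Lz&=F(z,y,s):=-z\big(\omega-\tfrac s2-ky+\ell z\big)+\tfrac12sy,& L\xi&=y-a,\label{E:Z}\\
\Lb y&=G(z,y,s):=y\big(\omega-\tfrac s2+kz-\ell y\big)-\tfrac12sz,& \Lb\xi&=a+z,\label{E:Y}
\end{align}
and $Ts=0$, $T\xi=\frac12(y+z)$. Here $\omega=1$; a change of units in Section \ref{S:CONV} will alter this value. For $C^1$ solutions these equations hold, as usual, along characteristics.

\subsection{Relations on the Shock}
Let $h=gm/p_s\in[0,1)$ be the pressure ratio, so that weak shocks have $h$ close to $1$. Let $j=-1/t_s'$ be the mass flux. The Rankine--Hugoniot conditions are
\begin{equation}\label{E:RH}
v_s=m^{-\nu}\frac{\mu+(1-\mu)h}{1-\mu+\mu h},\qquad j^2=\gamma m^\nu p_s(1-\mu+\mu h),\qquad u_s=gt_s+\frac{(1-h)p_s}{j}.
\end{equation}
Put
\[
X=\frac{C_s}j=\big(\mu+(1-\mu)h\big)^{-1/2}\in\big(1,\tfrac1M\big],\quad \theta=\frac{1-\mu}{1-\mu+\mu h},\quad \Lambda=1-\tfrac12(1-h)\theta\in[\tfrac12,1].
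\]
The derivative along the shock is $\frac d{d\sigma}=\frac12(X+1)L+\frac12(X-1)\Lb$, and $\frac{dh}{d\sigma}=-(1-a)h$. We apply it to $\ln p$, $u$ and $S$, and use \eqref{E:RH}:
\begin{align}
2a&=(X+1)y+(X-1)z,\label{E:B1}\\
a-(X-1)z&=X\big[h-\tfrac12(1-h)(1-\nu)+\Lambda(1-a)\big],\label{E:B2}\\
2\gamma s&=\gamma\nu-1+\mu\theta X^2(1-h)^2(1-a).\label{E:B3}
\end{align}
Thus $a,y,s$ on the shock are smooth functions of $(h,z)$. For $h=0$ they are given by
\begin{equation}\label{E:COLD}
(1+2M)b=M\nu-(1-M)z,\quad (1+M)y=M\nu+(1-2M)b,\quad s=\mu\nu+(1-2\mu)b .
\end{equation}
Whitham's characteristic rule \cite{W} amounts to setting $z=0$ here, which gives $b=\nu\varpi$.

\subsection{Admissible Data}
Let $(u,p,v)$ be $C^1$ on $m\ge1$ and constant for large $m$, with $p,v>0$. We call these data \emph{admissible} if at $m=1$ they satisfy \eqref{E:RH} with $h<1$ and the compatibility conditions \eqref{E:B2}--\eqref{E:B3}, with $a$ given by \eqref{E:B1}, and if for all $m\ge1$
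\begin{equation}\label{E:ADM}
0\le z\le z^\sharp,\qquad 0\le s\le s^\sharp,\qquad \frac1{2k}\sup_{m'\ge m}s(m')\le y\le2+z .
\end{equation}

\begin{remark}[A shock followed by a constant state]\label{R:EX}
There are admissible data of every shock strength. Choose any $p(0,1)>g$, and let $y_{\rm in},s_{\rm in}$ be given by \eqref{E:B1}--\eqref{E:B3} with $z=0$. Let $\varphi$ be a continuous nonincreasing cutoff with $\varphi(1)=1$, and integrate \eqref{E:YZS} with $(y,z,s)=(y_{\rm in}\varphi,0,s_{\rm in}\varphi)$. By Lemma \ref{L:SHOCK} these data are admissible, provided that $h\le h_0$ when $\gamma\nu<1$. They are constant outside an arbitrarily thin layer.
\end{remark}

\subsection{Main Theorem}
\textbf{Local Well-Posedness.} We use the following case of the $C^1$ theory of Cauchy and free boundary problems in Li--Yu \cite{LY}.

\begin{theorem}\label{T:LWP}
Let $C^1$ data with $p,v>0$, constant for large $m$, be given on $m\ge m_1>0$. There is a unique local $C^1$ solution of \eqref{E:LAG} in their domain of determinacy. If \eqref{E:RH}--\eqref{E:B3} hold at $m_1$ with $h<1$, there is a unique local $C^1$ solution behind a shock issuing from $m_1$. The existence time is bounded below in terms of the $C^1$ norm of the data and positive lower bounds for $p,v$ and, in the second case, $m_1$ and $1-h$.
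\end{theorem}

Our main result is as follows.

\begin{theorem}\label{T:MAIN}
Let $1<\gamma\le2$ and $0<\nu<1$. There are $h_0>0$ and an exponent
\begin{equation}
\frac{5M\nu}{7+10M}<\bar b<\frac{M\nu}{1+2M},
\end{equation}
both depending only on $(\gamma,\nu)$, with the following property. Take any $g\ge0$ and any admissible data. If $\gamma\nu<1$, assume also that $h\le h_0$ initially.
\begin{enumerate}
\item[(i)] The shock reaches $m=0$ at a finite time $t_*$. The solution exists, and is unique, in the class $C^1(\{m>0,\ t\ge t_s(m)\})$. In particular no other shock ever forms.
\item[(ii)] There are $A,\kappa>0$ such that, as $m\to0$,
\[
p_s=Am^{\nu-2\bar b}(1+O(m^\kappa)),\qquad u_s=\sqrt{\tfrac{2A}{\gamma+1}}\,m^{-\bar b}(1+O(m^\kappa)),
\]
and $S=((\gamma-1)\nu+2\bar b)\ln\frac1m+O(1)$ behind the shock.
\item[(iii)] As $\eta\to0$, the functions
\[
\big(\eta^{\bar b}u,\ \eta^{2\bar b-\nu}p,\ \eta^\nu v\big)\big(t_*+\eta^{1-\nu+\bar b}t,\ \eta m\big)
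\]
converge to a Sakurai solution with exponent $\bar b$, in $C^1_{\rm loc}$ of the whole region behind its shock. The limit depends on the data and on $g$ only through $A$.
\item[(iv)] For small $m$, $u(t,m)\asymp m^{-\bar b}$ uniformly in $t\ge t_*$. For every $t>t_*$ the density is positive on all of $\mathbb R$, and
\[
\int_x^\infty\rho(t,x')\,dx'\asymp\Big(\frac{t-t_*}{x}\Big)^{1/\bar b}\qquad\text{as }x\to\infty .
\]
\end{enumerate}
\end{theorem}

It follows that the $L^\infty$ bounds and the finite propagation speed of the isentropic theory fail for the full system, even for almost isentropic data.

\begin{cor}\label{C:SLAB}
Let $1<\gamma\le2$. There are bounded data for \eqref{E:MASS}--\eqref{E:ENERGY}, supported in a bounded interval, with physical vacuum at both ends and with $S$ of arbitrarily small total variation, having the following property. They generate an entropy solution of finite energy on an interval $[0,t_*+1]$ such that, for $t>t_*$, $\rho>0$ on $\mathbb R$ and both $u$ and $S$ are unbounded.
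\end{cor}

We do not treat curved geometry, $\gamma>2$, or data that violate \eqref{E:ADM}.

There are two main steps. In Section \ref{S:EST} we find a region for $(y,z,s)$ that is preserved by the equations and by the shock at every Mach number. It gives global existence and forces $h\to0$. In Section \ref{S:CONV} we compare the solution with a stationary solution $(\bar y,\bar z)(\xi)$. The main feedback is negative: a lower bound for $z$ gives upper bounds for $b$, $y$ and $s$, and hence for $z$, and conversely. We show that a full cycle of these implications is a contraction on the entire invariant region. Section \ref{S:PROOF} completes the proof.

\section{A Priori Estimates}\label{S:EST}
\subsection{Bounds on the Shock}
\begin{lemma}\label{L:SHOCK}
Let \eqref{E:B1}--\eqref{E:B3} hold with $0\le z\le z^\sharp$. If $\gamma\nu<1$, let $h\le h_0(\gamma,\nu)$ be small. Then
\[
1-a\gtrsim X-1,\qquad a\ge\nu/3,\qquad y^\flat\le y<a,\qquad 0\le s\le s^\sharp .
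\]
\end{lemma}
\begin{proof}
Equation \eqref{E:B2} reads
\begin{equation}\label{E:B2A}
(1+X\Lambda)(1-a)=1-Xh+\tfrac12X(1-h)(1-\nu)-(X-1)z .
\end{equation}
Here $1-Xh=(X-1)\frac{X^{-1}+\mu}{1-\mu}\ge(X-1)\frac M{1-M}$, and $z^\sharp<\frac M{1-M}$. This gives the first bound.

Since $\Lambda\ge\frac12$, \eqref{E:B2} also gives $(1+X\Lambda)a\ge\nu X\Lambda+(X-1)z$. Thus $a\ge\nu/3$, and by \eqref{E:B1}
\[
(1+X)y\ge\frac{2\nu X\Lambda+(1-X\Lambda)(X-1)z}{1+X\Lambda}.
\]
If $X\Lambda\ge1$, we use $(X-1)z\le\nu$ to get $y\ge\nu/(1+X)\ge y^\flat$. If $X\Lambda<1$, then $1<X<2$ and $y\ge\frac{2\nu X}{(1+X)(2+X)}\ge\frac\nu3\ge y^\flat$. Moreover $a-y=\frac12(X-1)(y+z)>0$.

By \eqref{E:B2A}, the last term in \eqref{E:B3} is at most $\mu X^2\frac{2+X(1-\nu)}{2+X}$. This increases with $X$, and its value at $X=1/M$ gives $s\le s^\sharp$. If $\gamma\nu\ge1$, then $s\ge0$ by \eqref{E:B3}. For any $\nu$, \eqref{E:COLD} gives $b>0$ and $s>\mu\nu$ at $h=0$, so $s\ge0$ for small $h$.
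\end{proof}

\subsection{The Invariant Region}
\begin{proposition}\label{P:INV}
Under the assumptions of Theorem \ref{T:MAIN}, consider a $C^1$ solution on a region behind the shock that contains the three backward characteristics of each of its points. Then the hypotheses of Lemma \ref{L:SHOCK} hold along the shock, $h$ decays exponentially in $\sigma$, and $y\ge y^\flat$ for $m\le1$. Moreover
\begin{equation}\label{E:INV}
y,z\ge0,\qquad y+z\le7e^{k\xi},\qquad 0\le\xi\le4(t-t_s)C_s/m .
\end{equation}
\end{proposition}
\begin{proof}
Let $Z(\xi)$ solve $Z'=kZ+s^\sharp/2$ with $Z(0)=z^\sharp$. To each $\Lb$-characteristic attach a constant $y_c$. It is $y^\flat$ if the characteristic starts on the shock, and $\frac1{2k}\sup_{m\ge m_0}s$ if it starts at $(0,m_0)$. We claim that
\begin{equation}\label{E:REGION}
0\le z\le Z(\xi),\quad y\ge y_c,\quad 0\le s\le s^\sharp,\quad a\le1,\quad \xi\ge0,\quad h\le h|_{\sigma=0}.
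\end{equation}
These hold initially, because $\xi=0$ at $t=0$ and $a=\frac12(y-z)|_{t=0}$ for $m>1$.

Assume \eqref{E:REGION}. Then $T\xi\ge0$, and Lemma \ref{L:SHOCK} gives the required values on the shock and $dh/d\sigma\le0$. Since $s\le2ky_c$ along the characteristic,
\[
F(0,y,s)\ge0,\qquad G(z,y_c,s)=y_c(1-\tfrac s2-\ell y_c)+z(ky_c-\tfrac s2)\ge0 .
\]
For the upper bound on $z$, the choice of $Z'$ removes $y$:
\[
F(Z,y,s)-(y-a)Z'\le F(Z,a,s^\sharp)\le F(Z,1,s^\sharp)=\ell(1+Z)(z^\sharp-Z)\le0 .
\]
Now let $V(t)$ be the largest amount by which an inequality in \eqref{E:REGION} fails up to time $t$, on a closed interval of existence. The same computations bound the failure for $z$, $\xi$ and $h$ by a multiple of $\int_0^tV$. This bound passes to the values of $a,y,s$ on the shock, which are Lipschitz in $(h,z)$, and then to $y$. Gronwall's inequality gives $V=0$.

As $h$ is nonincreasing, $1-a$ has a positive lower bound on the shock. So $h$ decays exponentially.

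Next $z\le Z\le e^{k\xi}$. Since $a\ge-1$, the function $\hat y=ye^{-k\xi}$ satisfies $\Lb\hat y\le\hat y(2-\ell\hat y)$, and it starts below $3$. Hence $\hat y\le2/\ell<6$. Finally $\xi_t=\frac{C_s}{2m}e^{-(1-\mu)\xi}(y+z)\le4C_s/m$, because $k\le1-\mu$.
\end{proof}

\subsection{Global Existence}\label{S:GLOBAL}
We prove part (i) of Theorem \ref{T:MAIN}. By \eqref{E:YZS} and Proposition \ref{P:INV}, for bounded $t$ and $m\ge m_1>0$ the solution is bounded in $C^1$, and $p,v,1-h$ are bounded below. By Theorem \ref{T:LWP} it continues until the shock reaches $m=0$. Since $a\le1$, we have $p_s\gtrsim m$ and $j\gtrsim m^{(1+\nu)/2}$. Hence $t_*=\int_0^1dm/j<\infty$.

For $m_1<1$, solve the Cauchy problem from time $t_s(m_1)$ on $m\ge m_1$. The same bounds show that the solution is global in its domain of determinacy, which is bounded by the $\Lb$-characteristic from $(t_s(m_1),m_1)$. Along this curve $\Lb\xi\ge\nu/3$, so $\xi\ge\frac\nu3\ln(m/m_1)$ while $m\le1$. By \eqref{E:INV}, the time at which it can reach a given $m\le1$ tends to infinity as $m_1\to0$. These domains therefore exhaust $\{m>0,\ t\ge t_*\}$. This proves existence and uniqueness. \qed

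Since $T\xi\ge y^\flat/2$, the pair $(\sigma,\xi)\in[0,\infty)^2$ is a coordinate system on $\{m\le1,\ t\ge t_s\}$.

\section{Convergence to the Self-similar Profile}\label{S:CONV}
\subsection{The Profile}
The following result is proved in Appendix \ref{A:PROFILE}.

\begin{proposition}\label{P:PROFILE}
There is $B\in(\frac57M,M)$ such that, with $\omega=(1+2B)/\nu$ and $\bar s=B+\mu$, the problem
\begin{equation}\label{E:ODE}
(1+\bar z)\bar y'=G(\bar z,\bar y,\bar s),\quad (\bar y-1)\bar z'=F(\bar z,\bar y,\bar s),\quad \bar y(0)=\frac{M+B}{1+M},\quad \bar z(0)=\frac{M-B}{1-M}
\end{equation}
has a smooth positive solution on $[0,\infty)$. It has exactly one sonic point $\xi_*>0$, where $\bar y=1$. On $[0,\xi_*]$, with $D=\omega-\bar s/2+\ell\bar z$ and $\Gamma=\bar y'/\bar y$,
\begin{gather}
D\ge2k,\qquad 2k\bar z\le\bar s,\qquad k\le\bar z'/\bar z\le\Gamma,\qquad \bar z'\le k\bar z+\bar s/2,\label{E:P1}\\
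(1+2\varpi)\bar z'\le D\bar z,\qquad 4\varpi\bar z'\le\tfrac7{10}\bar s\bar y .\label{E:P2}
\end{gather}
\end{proposition}

We set $\bar b=\nu B/(1+2B)$ and $z_*=\bar z(\xi_*)$. In the rest of this section we multiply $y,z,s,a,b$, the constants $y^\flat,z^\sharp,s^\sharp$ and the fields $L,\Lb$ by $\omega$. Then \eqref{E:Z}--\eqref{E:Y} hold with this $\omega$, and $\nu$ is replaced by $1+2B$ in \eqref{E:COLD}. Write $\tilde y=y-\bar y$, $\tilde z=z-\bar z$, $\tilde b=b-B$ and $Y=y/\bar y$. Then $a=1-2\tilde b$ and, up to errors $O(h)$,
\begin{equation}\label{E:DEV}
\tilde b=-\frac{1-M}{1+2M}\tilde z|_{\xi=0},\qquad \tilde y|_{\xi=0}=\frac{1-2M}{1+M}\tilde b,\qquad s-\bar s=(1-2\mu)\tilde b .
\end{equation}
Also $\bar s\le s^\sharp\le2ky$. Put $\delta=\frac{M-B}{1+2M}$. From $B\ge\frac57M$ and \eqref{E:P1} we get
\begin{equation}\label{E:CONST}
\delta\le\frac27\varpi,\quad \frac\delta{\bar s}\le\frac{2}{5(1+2M)},\quad \bar y\ge y_1:=\frac{12M}{7(1+M)},\quad \frac{\bar z}{\bar y}\le r_1:=\frac{1+M}{6(1-M)}\le\frac12
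\end{equation}
on $[0,\xi_*]$.

Below, $o(1)$ refers to $\sigma\to\infty$ and is uniform in $\xi$. Let $\epsilon_\pm\ge0$ be the smallest numbers such that
\[
1-\epsilon_--o(1)\le z/\bar z\le1+\epsilon_++o(1)\qquad\text{on }[0,\xi_*],
\]
and put $d_\pm=\frac25\epsilon_\pm$. Proposition \ref{P:INV} gives $\epsilon_-\le1$ and $\epsilon_+<\infty$. By \eqref{E:DEV} and $z|_{\xi=0}\le z^\sharp$ we have, up to $o(1)$,
\begin{equation}\label{E:BB}
-\tau\le\tilde b\le\delta\epsilon_-,\quad \tau:=\min(\delta\epsilon_+,\varpi-\delta),\qquad 1-\frac{d_+}{1+2M}\le\frac s{\bar s}\le1+d_- .
\end{equation}

\subsection{Estimate for $y$}
\begin{lemma}\label{L:Y}
On $[0,\xi_*]$ we have $1-d_+-o(1)\le Y\le e^{d_-}+o(1)$. For $\xi\ge\xi_*$ we have $y\ge1-d_+-o(1)$.
\end{lemma}
\begin{proof}
From \eqref{E:Y} and \eqref{E:ODE},
\begin{equation}\label{E:LNY}
\Lb\ln Y=-\Big(\ell-\frac{\bar s\bar z}{2y\bar y}\Big)\tilde y-\Big(\Gamma-k+\frac s{2y}\Big)\tilde z+\Big(2\Gamma-\frac{1-2\mu}2\big(1+\frac{\bar z}y\big)\Big)\tilde b+O(h).
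\end{equation}
On $[0,\xi_*]$ the first bracket is at least $\ell-k/2>0$. The second lies in $[0,\Gamma]$. The third lies in $[0,2\Gamma]$, since $\bar z\le y$ and $2\Gamma\ge1$. Also $\Lb\xi=a+z\ge1-2\delta-o(1)$. Along an $\Lb$-characteristic we therefore have, up to $o(1)$,
\[
\frac{d\ln Y}{d\xi}\le\epsilon_-\frac{(\bar z+2\delta)\Gamma}{1-2\delta}\quad\text{if }Y\ge1,\qquad
\frac{d\ln Y}{d\xi}\ge-\epsilon_+\frac{(\bar z+2\delta)\Gamma}{1-2\delta}\quad\text{if }Y\le1 .
\]
The characteristic starts on the shock at a larger value of $\sigma$. There $Y-1$ lies, up to $o(1)$, between $-c_0\epsilon_+$ and $c_0\epsilon_-$, where $c_0=\frac{(1-2M)\delta}{M+B}\le\frac{1-2M}{6(1+2M)}$. By \eqref{E:CONST} and \eqref{E:N4},
\begin{equation}\label{E:GAIN}
c_0+\int_0^{\xi_*}\frac{(\bar z+2\delta)\Gamma}{1-2\delta}\,d\xi\le c_0+\frac{r_1(1-y_1)+2\delta\ln(1/y_1)}{1-2\delta}\le\frac25 .
\end{equation}
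This proves the first claim. The second follows because $G>0$ for $y^\flat\le y\le1$.
\end{proof}

\subsection{Barriers for $z$}
For a positive, nondecreasing, continuous and piecewise $C^1$ function $Z(\xi)$, define
\[
\mathcal R[Z]=\big(F(Z,y,s)-(y-a)Z'\big)/Z .
\]
\begin{lemma}\label{L:BAR}
If $Z\gtrsim e^{k\xi}$ and $\mathcal R[Z]\le o(1)$, then $z\le(1+o(1))Z$. If $Z$ is bounded and $\mathcal R[Z]\ge-o(1)$, then $z\ge(1-o(1))Z$.
\end{lemma}
\begin{proof}
The quotient $q=z/Z$ satisfies
\begin{equation}\label{E:Q}
Lq=q\,\mathcal R[Z]+(1-q)\Big(\ell z+\frac{sy}{2Z}\Big).
\end{equation}
Since $y<a$ on the shock, backward $L$-characteristics remain in $\xi\ge0$ down to $\sigma=0$. In the first case $q$ is bounded by \eqref{E:INV}, and the last factor has a positive lower bound where $q\ge1$. In the second case it has a positive lower bound for large $\sigma$, because $s$ and $y$ do. Integrating \eqref{E:Q} gives both claims.
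\end{proof}

For a constant $\Theta>0$, \eqref{E:ODE} and \eqref{E:DEV} give
\begin{equation}\label{E:RES}
\frac{2\bar z}{\bar s\bar y}\,\mathcal R[\Theta\bar z]=\frac{sY}{\bar s\Theta}-(1-\chi+\chi Y)-K\tilde b-\frac{2\ell\bar z^2}{\bar s\bar y}(\Theta-1)+O(h).
\end{equation}
Here, on $[0,\xi_*]$, by \eqref{E:P1}--\eqref{E:P2},
\[
\chi=\frac{2(\bar z'-k\bar z)}{\bar s}\in[0,1],\qquad K=\frac{4\bar z'-(1-2\mu)\bar z}{\bar s\bar y}\in[0,K_0],\qquad K_0=\frac7{10\varpi}.
\]
Note that $K_0\delta\le\frac15$. At the sonic point $F=0$, so
\begin{equation}\label{E:DSTAR}
D_*:=\omega-\tfrac{\bar s}2-k+\ell z_*=\frac{\bar s}{2z_*}\ge k .
\end{equation}

\subsection{The Contraction}
\begin{proposition}\label{P:CONTR}
We have $\epsilon_+=\epsilon_-=0$.
\end{proposition}
\begin{proof}
We omit the errors $o(1)$, which Lemma \ref{L:BAR} allows.

\underline{Upper barrier.} Let $\Theta=e^{d_-}(1+\max(d_-,d_+))$ and $s_+=(1+d_-)\bar s$. Take $Z=\Theta\bar z$ on $[0,\xi_*]$, and continue it by $Z'=kZ+s_+/2$. We show that $\mathcal R[Z]\le0$.

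On $[0,\xi_*]$, $\mathcal R[Z]$ is affine in $Y$, so it suffices to check $Y=0$ and $Y=e^{d_-}$. At $Y=0$ it is nonincreasing in $\tilde b$ by \eqref{E:RES}. At $\tilde b=-\varpi$ it is at most $-D+(1+2\varpi)\bar z'/\bar z\le0$. At $Y=e^{d_-}$ the right side of \eqref{E:RES} is at most
\[
\frac{(1+d_-)e^{d_-}}\Theta-1\quad\text{if }\tilde b\ge0,\qquad \frac{e^{d_-}}\Theta-1+K_0\tau\quad\text{if }\tilde b\le0 .
\]
The first expression is nonpositive. So is the second, because
\[
\frac{1}{1-K_0\tau}-1\le\frac{K_0\delta\epsilon_+}{\frac3{10}+K_0\delta}\le d_+ .
\]

For $\xi\ge\xi_*$, we use $s\le s_+$, $Z\ge\Theta z_*$ and \eqref{E:DSTAR}:
\[
\mathcal R[Z]\le\frac{as_+}{2Z}-\big(\omega-\tfrac s2-ka+\ell Z\big)\le\frac{(1-2\tilde b)(1+d_-)}\Theta D_*-D_*-(\tfrac12+2\mu)\tilde b .
\]
Since $\frac12+2\mu\le\frac85D_*$, this is nonpositive if $\Theta\ge(1+d_-)\frac{1+2\tau}{1-8\tau/5}$. That holds, because $\tau\le\frac14-\delta$ and $\delta\le\frac1{14}$ give
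\[
\frac{1+2\tau}{1-8\tau/5}-1\le\frac{18\delta\epsilon_+}{3+8\delta}\le d_+ .
\]

Lemma \ref{L:BAR} now gives $1+\epsilon_+\le\Theta$. Recall that $d_-\le\frac25$. If $d_+\le d_-$, then $e^{d_-}\le(1-d_-)^{-1}$ gives $\epsilon_+\le\frac{2d_-}{1-d_-}$. If $d_+\ge d_-$, then $e^{d_-}\le\frac{2+d_-}{2-d_-}$ gives $\epsilon_+\le\frac{10d_-}{6-7d_-}\le\frac{2d_-}{1-d_-}$. In both cases
\begin{equation}\label{E:UP}
d_+\le\frac{4d_-}{5(1-d_-)}\le\frac8{15}.
\end{equation}

\underline{Lower barrier.} Now let
\[
\Theta=(1-d_+)\min\Big\{\frac{1-d_+}{1+d_+},\ 1-\frac{\epsilon_-}5\Big\}.
\]
Take $Z=\Theta\bar z$ on $[0,\xi_*]$ and $Z=\Theta z_*$ beyond. We show that $\mathcal R[Z]\ge0$.

On $[0,\xi_*]$, Lemma \ref{L:Y} gives $\max(1,Y)\le Y/(1-d_+)$. So the right side of \eqref{E:RES} is at least
\[
Y\Big(\frac s{\bar s\Theta}-\frac{1+K_0\max(\tilde b,0)}{1-d_+}\Big).
\]
If $\tilde b\le0$, this is nonnegative because $s/\bar s\ge1-d_+$. If $\tilde b\ge0$, it is nonnegative because $s\ge\bar s$ and $K_0\tilde b\le\epsilon_-/5$.

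For $\xi\ge\xi_*$, put $w=d_+/(1+2M)$. As $F$ increases with $y$ and $s$, we may replace them by $1-d_+$ and $(1-w)\bar s$. Then \eqref{E:DSTAR} gives
\[
\mathcal R[Z]\ge D_*\Big(\frac{(1-w)(1-d_+)}\Theta-1-d_+-z_*w\Big).
\]
Since $z_*\le\bar s\le2M$, we have $\frac{1-w}{1+d_++z_*w}\ge\frac{1-(1+z_*)w}{1+d_+}\ge\frac{1-d_+}{1+d_+}$. Hence $\mathcal R[Z]\ge0$.

Lemma \ref{L:BAR} gives $1-\epsilon_-\ge\Theta$. Together with \eqref{E:UP}, this yields
\[
\epsilon_-\le\max\Big\{\frac{d_+(3-d_+)}{1+d_+},\ \frac54d_+\Big\}\le\frac{3d_+}{1+\frac43d_+}\le\frac{\frac{12}5d_-}{1+\frac1{15}d_-}\le\frac{24}{25}\epsilon_- .
\]
So $\epsilon_-=0$, and then $\epsilon_+=0$ by \eqref{E:UP}.
\end{proof}

\subsection{Rate of Convergence}
\begin{proposition}\label{P:RATE}
There is $\kappa>0$ such that $|\tilde b|+|\tilde y|+|\tilde z|\lesssim e^{-\kappa\sigma}$ on every bounded interval of $\xi$.
\end{proposition}
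\begin{proof}
Let $\xi_1=\xi_*+\eta$ with $\eta>0$ small. The two barriers above, now with $\Theta=1$, give $|\tilde z|\lesssim\eta+o(1)$ on $[\xi_*,\xi_1]$. Lemma \ref{L:Y} and \eqref{E:LNY} then give $|\tilde y|\lesssim\eta^2+o(1)$ there. As $\bar y'(\xi_*)>0$, we have $y-a\gtrsim\eta$ at $\xi_1$ for large $\sigma$. So backward $L$-characteristics stay in $[0,\xi_1]$ while $\sigma$ is large.

For large $\sigma_0$, let $E(\sigma_0)$ be the supremum of $|\tilde z|/\bar z$ over $\sigma\ge\sigma_0$, $\xi\le\xi_1$. The bounds on $\chi$, $K$ and the coefficients of \eqref{E:LNY} hold on $[0,\xi_1]$ up to $O(\eta)$. For $\sigma\ge\sigma_0$, the proof of Lemma \ref{L:Y} gives, up to $O(h(\sigma_0))$,
\[
|\tilde b|\le\delta E(\sigma_0),\qquad |Y-1|\le(\tfrac25+O(\eta))E(\sigma_0).
\]
For $\Theta=1$ the right side of \eqref{E:RES} is
\[
(1-\chi)(Y-1)+\big((1-2\mu)Y/\bar s-K\big)\tilde b+O(h).
\]
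Its modulus is at most $(\frac45+O(\eta))E(\sigma_0)+O(h(\sigma_0))$, since $\delta/\bar s\le\frac25$ and $K_0\delta\le\frac15$. Fix $\eta$ small, and integrate \eqref{E:Q} with $Z=\bar z$ over a $\sigma$-interval of large fixed length $N$. We obtain
\[
E(\sigma_0+N)\le\tfrac9{10}E(\sigma_0)+O(h(\sigma_0)).
\]
Since $h$ decays exponentially, the claim follows on $[0,\xi_1]$.

As $G>0$ for $y$ near $1$, the bound $y-a\gtrsim\eta$ persists for all $\xi\ge\xi_1$ and large $\sigma$. There $\xi$ increases along both families of characteristics, and $|d\sigma/d\xi|$ is bounded. Subtract \eqref{E:ODE} from \eqref{E:Z}--\eqref{E:Y} and apply Gronwall's inequality in $\xi$. This extends the estimate to any bounded interval.
\end{proof}

\section{Proof of the Main Theorem}\label{S:PROOF}
We return to the original units. Part (i) was proved in Section \ref{S:GLOBAL}. By Proposition \ref{P:RATE}, $m\partial_m\ln p_s=\nu-2\bar b+O(m^\kappa)$. Integrating and using \eqref{E:RH} gives (ii), after decreasing $\kappa$.

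For (iii), we have $p=p_se^{-\xi}$ and $v=v_se^{\xi/\gamma}$. From $T\xi=\frac12(y+z)$ and $Tu=\frac p{2C}(y-z)$,
\begin{equation}\label{E:REC}
t-t_*=-\int_0^m\frac{dm'}j+\frac m{C_s}\int_0^\xi\frac{2e^{(1-\mu)\xi'}}{y+z}\,d\xi',\qquad
u=u_s+\frac{p_s}{C_s}\int_0^\xi e^{-\mu\xi'}\frac{y-z}{y+z}\,d\xi' .
\end{equation}
Under the rescaling in (iii), the quantities on the shock converge to the pure powers determined by $A$, and $(y,z)$ converges to $(\bar y,\bar z)/\omega$. So \eqref{E:REC} converges, locally uniformly in $(m,\xi)$, to a parametrization of a smooth function of the form \eqref{E:SAK}. In the limit $t$ is strictly increasing in $\xi$, and it tends to infinity with $\xi$ by \eqref{E:INV}. First derivatives converge by \eqref{E:YZS}. Hence the limit solves \eqref{E:LAG}, and it satisfies \eqref{E:RH} with $g=h=0$. It is a Sakurai solution.

For (iv), note that $p_s/C_s\asymp m^{-\bar b}$ and $t_*-t_s\asymp m/C_s$. By \eqref{E:REC}, $|u|\lesssim m^{-\bar b}$ for $m\le1$. Since $p\le p_s\to0$ as $m\to0$, conservation of momentum gives, for $t\ge t_*$,
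\[
\int_0^mu(t,m')\,dm'=\int_0^tp(t',m)\,dt'\ge\int_{t_s}^{t_*}p_se^{-\xi}\,dt'\gtrsim m^{1-\bar b}.
\]
The last step uses that $\xi$ is bounded for $t'\le t_*$, by \eqref{E:INV}. For a small fixed $c>0$, the interval $(0,cm)$ contributes at most half of this lower bound. As $u_m\le0$ by \eqref{E:YZS}, it follows that $u(t,cm)\gtrsim m^{-\bar b}$. Thus $u\asymp m^{-\bar b}$, and
\[
x(t,m)-x(t_*,m)\asymp(t-t_*)m^{-\bar b}
\]
for small $m$. The position $x(t_*,m)$ stays bounded as $m\to0$, because $v(t_*,m)\lesssim m^{-\nu}$. So for $t>t_*$ the map $m\mapsto x(t,m)$ is a diffeomorphism of $(0,\infty)$ onto $\mathbb R$, and (iv) follows. \qed

\begin{proof}[Proof of Corollary \ref{C:SLAB}]
Take $\nu=1/\gamma$, $g>0$, and the data of Remark \ref{R:EX} with a weak shock and a thin layer. The total variation of $S$ is then as small as we wish. For $t\le t_*+1$ the solution is constant near some large mass $m_2$. Make the velocity there zero by a Galilean transformation, and reflect the part $m\le m_2$ about this particle.

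Since $\bar b<\nu/4$, the functions $u^2$, $pv$ and $S$ are integrable in $m$, and the fluxes $p$ and $pu$ tend to zero as $m\to0$, uniformly in $t$. We may therefore write the conservation laws and the entropy inequality on $m\ge m_1$ and let $m_1\to0$. The result is an entropy solution of \eqref{E:MASS}--\eqref{E:ENERGY} with finite energy. Parts (ii) and (iv) give the remaining claims.
\end{proof}

\appendix
\section{Construction of the Profile}\label{A:PROFILE}
We prove Proposition \ref{P:PROFILE}. Fix $B\in[\frac57M,M]$ and drop the bars. Put $r=z/y$, $y_0=\frac{M+B}{1+M}$ and $\Gamma=G/(y(1+z))$. Since $B\ge\mu$,
\[
2\mu\le s\le2B,\qquad \omega-\tfrac s2>1+\tfrac s2\ge2k .
\]
So $D>2k$. The positive root of $F(z,1,s)=0$ satisfies $z_*=\frac s{2(D-k)}<\frac s{2k}<y_0$. On the rectangle $y_0\le y\le1$, $0<z\le z_*$ we thus have $r<1$ and
\begin{equation}\label{E:GAM}
(1+z)(\Gamma-k)=\omega-\tfrac s2-k-\ell y-\tfrac12sr>\tfrac s2(1-r)>0 .
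\end{equation}

\underline{The regular branch.} The point $(1,z_*)$ is a saddle of the vector field $((y-1)G,(1+z)F)$, with eigenvalues $G>0$ and $(1+z_*)F_z<0$. Its unstable manifold is a smooth graph $z=\mathcal Z(y)$ with positive slope at $y=1$, and it depends continuously on $B$. Parametrized by $y'=y\Gamma$, it solves the differential equations in \eqref{E:ODE}.

Just to the left of $y=1$ we have $F<0$ on this branch. At a zero of $F$ with $y<1$ we would have $z'=0$ and $F'=F_yy'>0$, so there is no last such zero. Hence the branch continues down to $y_0$, with $F<0$, $z'>0$ and $0<z<z_*$. Since $F(z,1,s)\ge0$ there,
\[
z'=F_y-\frac{F(z,1,s)}{1-y}\le kz+\frac s2 .
\]

\underline{Bounds on $z'/z$.} For a smooth function $\psi(y,z)$ set
\[
\Phi=(1-y)\psi+F/z,\qquad J=y\Gamma\,\Phi_y+z\psi\,\Phi_z .
\]
On the branch, $\Phi=(1-y)(\psi-z'/z)$ and $\Phi'=J+z\Phi_z(z'/z-\psi)$. At the sonic point this gives $J=(z'/z-\psi)(y'-z\Phi_z)$, and $\Phi_z<0$ there. At any other zero of $\Phi$ it gives $\Phi'=J$. Consequently, if $J$ has a fixed strict sign at all zeros of $\Phi$ on the branch, then $z'/z-\psi$ has that sign for $y_0\le y\le1$. We use this three times.

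(a) Let $\psi=k$. At a zero of $\Phi$ we have $\frac s{2r}=D-k$, so $\frac s{2r}(1-r)\ge\ell(1+z)$. By \eqref{E:GAM},
\[
J=\frac s{2r}(\Gamma-k)-k\ell z>\ell\big(\tfrac s2-kz\big)>0 .
\]
Hence $z'/z>k$.

(b) Let $\psi=\Gamma$. At fixed $r$, $(1+z)\Phi$ is a quadratic polynomial in $y$, with constant term $\frac s{2r}(1-r^2)$ and leading coefficient $\ell(1-r^2)$. At a zero, therefore,
\[
J=-\frac{\Gamma(1-r^2)}{1+z}\Big(\frac s{2r}-\ell y^2\Big)<0 .
\]
Hence $z'/z<\Gamma$. This completes \eqref{E:P1}.

(c) Let $\psi=D/(1+\lambda)$ with $\lambda=\frac52\varpi$, so that $\Phi=\frac s{2r}+ky-(\lambda+y)\psi$. On the branch $z(D-ky)\ge\frac12sy\ge\mu y$, and therefore
\[
(1+z)(D-ky+\ell z-\Gamma)=z(D-ky)+\ell z(1+z)-\mu(y+z)+\tfrac12sr\ge0 .
\]
At a zero of $\Phi$ it follows that
\[
\frac J\psi=\lambda(\Gamma-\psi)-y(\psi-k)-\frac{\lambda+y}{1+\lambda}\ell z\le(1-\lambda)ky-(y-\lambda^2)\frac{D+\ell z}{1+\lambda}<0 .
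\]
The last step uses $D>2k$ and $2(y-\lambda^2)\ge(1-\lambda^2)y$, which follows from \eqref{E:N1} because $y\ge y_0\ge y_1$. Hence $z'/z<\psi$, which gives the first part of \eqref{E:P2}. Also $\Phi\ge0$, that is,
\begin{equation}\label{E:RB}
\frac s{2r}\ge(\lambda+y)\psi-ky\ge\big(\lambda+\tfrac12(1-\lambda)y\big)\psi .
\end{equation}
Since $\frac{4z'}{sy}=2\frac{z'/z}{s/(2r)}$, the second part of \eqref{E:P2} follows from \eqref{E:N2}.

\underline{Choice of $B$.} We need $\mathcal Z(y_0)=\frac{M-B}{1-M}$. For $B=M$ the left side is larger. For $B=\frac57M$ we have $y_0=y_1$, the right side equals $r_1y_1$, and $D\ge1+\frac32B-\frac\mu2\ge1+\frac45M$. Then \eqref{E:RB} and \eqref{E:N3} give $\mathcal Z(y_1)<r_1y_1$. A suitable $B$ exists by continuity.

Beyond the sonic point $z$ stays positive, since $F(0,y,s)>0$. Also $y-1$ stays above a positive constant once it has left $0$, since $G>0$ for $y$ near $1$. There $y'\lesssim y$ and $z'\lesssim1+z$, so the solution is global. \qed

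\section{Elementary Inequalities}
\begin{lemma}
Let $0<M\le\frac12$ and $\lambda=\frac52\varpi$, and let $y_1,r_1$ be as in \eqref{E:CONST}. Then
\begin{gather}
\lambda^2\le\frac{y_1}{2-y_1},\label{E:N1}\\
\frac{2\varpi}{\lambda+\frac12(1-\lambda)y_1}\le\frac7{10},\label{E:N2}\\
\big(1+\tfrac45M\big)\frac{\lambda+y_1}{1+\lambda}-ky_1>\frac{\frac57M+\mu}{2r_1},\label{E:N3}\\
\frac{1-2M}{6(1+2M)}+\frac{7(1+2M)r_1(1-y_1)+4M\ln(1/y_1)}{7+10M}\le\frac25 .\label{E:N4}
\end{gather}
\end{lemma}
\begin{proof}
Inequality \eqref{E:N1} is $24-79M+71M^2\ge0$. This polynomial decreases on $[0,\frac12]$ to the value $\frac94$.

In \eqref{E:N2}, the denominator divided by $\varpi$ is $\frac52+\frac{3(2-M)}{7(1+M)}\ge\frac{41}{14}$.

After multiplication by $7(1+M)(2+9M)/M$, \eqref{E:N3} becomes
\[
\big(1+\tfrac45M\big)(59+83M)>(21+6M-15M^2)(2+9M).
\]
The difference of the two sides is $17-70.8M+42.4M^2+135M^3$. Since $135M^3\ge45M-10$, it is at least $7-25.8M+42.4M^2$, which has negative discriminant.

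For \eqref{E:N4} we use
\[
\frac{7+10M}{1+2M}\le7-2M,\qquad 7(1+2M)r_1(1-y_1)=\frac{(1+2M)(7-5M)}{6(1-M)}\le\frac{7+16M+12M^2}6 .
\]
These reduce the claim to $\ln(1/y_1)\le\frac7{60M}+1-\frac23M$. For $M\le\frac25$,
\[
\ln\frac1{y_1}\le\ln5-1+\frac1{5y_1}<0.73+\frac7{60M},\qquad 1-\tfrac23M>0.73 .
\]
For $M\ge\frac25$, the left side is at most $\ln\frac{49}{24}<0.72$ and the right side is at least $0.9$.
\end{proof}

\end{document}
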